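\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hG}{\widehat G}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\clip}{clip}

\title[A complete derandomization of PhaseLift]{A Complete Derandomization of PhaseLift for Coded Diffraction Patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A coded diffraction pattern is the squared modulus of the Fourier transform of a masked signal. PhaseLift is known to recover a fixed signal of length $d$ from a logarithmic number of such patterns if the masks are random. We show that randomness is unnecessary. A deterministic polynomial-time algorithm produces $(\log d)^{O(1)}$ masks with entries in $\{0,\pm1,\pm\ii\}$ from whose patterns PhaseLift recovers \emph{every} signal, with noise amplified by a polylogarithmic factor. With $(\log d)^{O(\log\log\log d)}$ masks, the amplification is bounded by a universal constant, even if an arbitrary small constant fraction of the data is missing. Such stability is impossible with $o(\log d)$ masks. The results hold for the Fourier transform on any finite abelian group and extend to approximately low-rank matrices. The main ingredient is a deterministic construction of Kashin representations that are compatible with translations.
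\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite abelian group of order $d$, for instance $\ZZ_d$ for a one-dimensional signal or $\ZZ_{d_1}\times\ZZ_{d_2}$ for an image. We want to recover $x\in\CC^G$, up to a global phase, from its \emph{coded diffraction patterns}
\begin{equation}\label{eq:data}
 y(l,\xi)=\Big|\sum_{t\in G}\xi(t)D_l(t)x(t)\Big|^2,
 \qquad l=1,\dots,L,\quad \xi\in\hG .
\end{equation}
Here $\hG$ is the group of characters and the \emph{masks} $D_l\colon G\to\CC$ are known. This is the standard model for diffraction imaging with structured illumination.

The data are linear in the matrix $xx^*$, and \emph{PhaseLift} \cite{CESV} searches for this matrix with a semidefinite program. For $O(d)$ Gaussian measurement vectors it recovers all signals, with a noise sensitivity that does not depend on $d$ \cite{CSV,CL}. Gross, Krahmer and Kueng \cite{GKK15} asked how much of this survives with more structure and less randomness, and named \eqref{eq:data} as the leading example. They obtained a partial derandomization by drawing the measurement vectors independently from a $t$-design. For $4$-designs their sampling rate has since been reduced to $O(d\log d)$ \cite{KRT} and to $O(d)$ \cite{HLa}.

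For \eqref{eq:data} itself, Cand\`es, Li and Soltanolkotabi \cite{CLS} showed that $O(\log^4d)$ masks suffice. This was improved to $O(\log^2d)$ in \cite{GKK17} and recently to $O(\log d)$ by Huang and Li \cite{HLb}. Noisy data are treated in \cite{HWZ,CJWX}. All these results use masks with independent random entries. To our knowledge, they also concern a signal that is fixed before the masks are drawn.

Deterministic results have been weaker. A few explicit masks suffice for signals that satisfy a non-vanishing condition \cite{CESV,JEH}. Bandeira, Chen and Mixon \cite{BCM} recover all signals from $O(\log d)$ masks built from a small-bias set, but they use a combinatorial algorithm and noiseless data. Kech \cite{Kech} gave $5d-6$ explicit vectors for which PhaseLift is exact. These are not of the form \eqref{eq:data} and come with no dimension-free error bound. In fact, as noted in \cite{CDFF}, the known deterministic frames of any form have either a large stability constant or very many vectors.

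In this paper we construct deterministic masks for which PhaseLift is stable on all signals.

\subsection{Kashin representations as a tool for derandomization}

A \emph{Kashin representation} of a vector is an expansion in a redundant frame in which no coefficient is much larger than the average \cite{Kashin,LV}. Suppose every signal has one. In frame coordinates, phase retrieval then resembles the completion of an incoherent low-rank matrix. For that problem it is enough to know the entries on the edges of an expander \cite{HSS,BJ}. Such entries can be obtained from intensities by polarization, an idea due to Alexeev, Bandeira, Fickus and Mixon \cite{ABFM} and adapted to masks in \cite{BCM}.

The difficulty lies in the frame. Indyk \cite{Indyk} and Guruswami, Lee and Razborov \cite{GLR} spread out vectors deterministically in $O(\log\log d)$ rounds, and we borrow that schedule. Their rounds, however, cut the coordinates into blocks. A frame comes from masks only if its construction commutes with all translations of $\hG$, and for prime $d$ there is no nontrivial invariant partition into blocks.

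We use sparse convolutions instead. A single spectral condition, which can be enforced in polynomial time, makes such a convolution nearly isometric and also prevents large entries of the input from meeting in the same output. Together these two properties lower the peak of a vector by a polynomial factor (Lemma~\ref{lem:spread}).

\subsection{Main results}

Let $\cA$ be the linear map on Hermitian matrices for which $\cA(xx^*)$ is the array \eqref{eq:data}. We measure matrices in the trace norm $\|\cdot\|_1$, and arrays by the average of the moduli of their entries, written $\|\cdot\|_{L^1}$. If all masks are bounded by $1$, then $\|\cA(Z)\|_{L^1}\le\|Z\|_1$.

Suppose the data $y$ are available on a set $\Omega$ of pairs $(l,\xi)$. We use PhaseLift in the form
\begin{equation}\label{eq:program}
 \text{minimize}\quad \tr X+\kappa\,\|1_\Omega(\cA(X)-y)\|_{L^1}
 \qquad\text{subject to}\quad X\ge0 .
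\end{equation}
For $X\ge0$, let $\tau_r(X)$ be the sum of all its eigenvalues except the $r$ largest.

\begin{definition}
A list of masks is \emph{$(r,\kappa)$-reliable} if the following holds for every $X_0\ge0$, every real array $e$, and every $\Omega$ that omits at most a fraction $1/\kappa$ of the pairs $(l,\xi)$. If $y=\cA(X_0)+e$, then every solution $X^\sharp$ of \eqref{eq:program} obeys
\begin{equation}\label{eq:error}
 \|X^\sharp-X_0\|_1\le 4\tau_r(X_0)+4\kappa\|1_\Omega e\|_{L^1}.
\end{equation}
\end{definition}

Phase retrieval is the case $r=1$, $X_0=xx^*$. The first error term then vanishes, and recovery from noiseless data is exact.

\begin{theorem}[Main Theorem]\label{thm:main}
There is a universal constant $C$ with the following property. Let $G$ be an abelian group of order $d\ge100$, given as a product of cyclic groups. In each of the following cases, a deterministic algorithm computes, in time polynomial in $d$, a number $\kappa$ and $(r,\kappa)$-reliable masks
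\[
 D_1,\dots,D_L\colon G\to\{0,\pm1,\pm\ii\}.
\]
\begin{enumerate}
\item[(a)] The rank $1\le r\le d$ is arbitrary, and
\[
 L\le(r\log d)^C,\qquad \kappa\le(r\log d)^C .
\]
\item[(b)] The rank $r$ is fixed, and for a constant $C_r$ that depends only on $r$,
\[
 L\le C_r(\log d)^{C\log\log\log d},\qquad \kappa\le C_r .
\]
\end{enumerate}
\end{theorem}

The signal, the noise and the missing data may all be chosen with knowledge of the masks. The proof also gives
\begin{equation}\label{eq:bilip}
 \frac1{2\kappa}\|xx^*-zz^*\|_1\le\|\cA(xx^*-zz^*)\|_{L^1}\le\|xx^*-zz^*\|_1
 \qquad\text{for all }x,z\in\CC^G .
\end{equation}
Part (b) therefore provides $d^{1+o(1)}$ deterministic measurement vectors that are as well conditioned as Gaussian ones, up to a universal factor.

The number of masks in (b) has to grow with $d$, whatever recovery algorithm is used. The following elementary bound is an analogue, for arbitrary masks, of the lower bound for random erasure masks in \cite{GKK17}.

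\begin{theorem}[Converse bound]\label{thm:converse}
If $L$ masks bounded by $1$ satisfy the first inequality in \eqref{eq:bilip}, then $L\ge\log d/\log(1+\kappa)$.
\end{theorem}

\subsection{Outlook}

Our bounds on $L$ do not match Theorem~\ref{thm:converse}. For $r=1$, the proof of (a) gives $L=O(\log^{12}d)$, and the bound in (b) is slightly more than polylogarithmic. We do not know how to construct $O(\log d)$ masks with bounded $\kappa$. The constants are large, and we make no claim about practical image sizes. Finally, our masks are the output of an algorithm, and it would be interesting to have a closed formula for them.

\section{Technical Background and Notation}

\subsection{Vectors, matrices and norms}

The space $\CC^G$ carries the usual Euclidean norm and has standard basis $(e_t)$. Inner products are linear in the second argument. For a Hermitian matrix, $\|Z\|_\infty$ is the operator norm. For other linear maps we write $\|\cdot\|$.

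Every finite set other than $G$ carries the uniform \emph{probability} measure. The symbols $\EE$ and $\|\cdot\|_{L^p}$, and the word \emph{density}, refer to that measure. We write $[n]=\{1,\dots,n\}$, and $C_0,C_1,\dots$ are universal constants.

For a function $f$ and $\theta>0$, the function $\clip_\theta f$ has the same phase as $f$ and modulus $\min(|f|,\theta)$. It is the pointwise best approximation to $f$ that is bounded by $\theta$, and $|f-\clip_\theta f|=(|f|-\theta)_+$.

\subsection{Fourier analysis}

We write $\hG$ additively and set $\widehat x(\xi)=\sum_t\xi(t)x(t)$. Then
\begin{equation}\label{eq:fourier}
 \|\widehat x\|_{L^2}=\|x\|,\qquad \|\widehat x\|_{L^\infty}\le\sqrt d\,\|x\|,\qquad
 \widehat{\alpha x}(\xi)=\widehat x(\xi+\alpha)\quad(\alpha\in\hG).
\end{equation}
In particular, a fixed linear combination of translates of $\widehat x$ equals $\widehat{Wx}$ for some mask $W$.

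\subsection{Large deviation bounds}

Probability enters only through the following standard estimate, which we will derandomize.

\begin{lemma}\label{lem:bernstein}
Let $X_1,\dots,X_R$ be independent. Suppose each is a sum of independent centered complex random variables $\zeta_j$ with $|\zeta_j|\le c_j$ and $\sum_jc_j^2\le4$. Then $\Delta=\frac1R\sum_\rho(|X_\rho|^2-\EE|X_\rho|^2)$ satisfies
\[
 \big(\EE|\Delta|^{2p}\big)^{1/(2p)}\le C_1\big(\sqrt{p/R}+p/R\big)\qquad(p\ge1).
\]
\end{lemma}

Indeed, Hoeffding's inequality shows that the real and imaginary parts of $X_\rho$ are subgaussian, so $|X_\rho|^2$ is subexponential, with universal constants. The claim follows by integrating the tail bound in Bernstein's inequality \cite[Theorems 2.2.6 and 2.8.1]{Ver}.

\section{Problem Setup}

\subsection{Modelling the measurement process}

For masks $W,W'$ and a Hermitian matrix $Z$, define the \emph{cross pattern}
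\[
 I_{W,W'}(Z)(\xi)=\sum_{s,t\in G}\xi(s)W(s)\,Z_{st}\,\overline{\xi(t)W'(t)},
\]
and put $I_W=I_{W,W}$. Thus $I_{W,W'}(xx^*)=\widehat{Wx}\cdot\overline{\widehat{W'x}}$ and $\cA(Z)(l,\xi)=I_{D_l}(Z)(\xi)$. Diagonalizing $Z$ and using Cauchy--Schwarz and \eqref{eq:fourier} gives
\begin{equation}\label{eq:upper}
 \|I_{W,W'}(Z)\|_{L^1}\le\max|W|\cdot\max|W'|\cdot\|Z\|_1 .
\end{equation}
Cross patterns are not measured directly. The next lemma controls them by ordinary patterns of masks over our five-letter alphabet.

\begin{lemma}\label{lem:alphabet}
Let $W,W'$ be masks bounded by $M$, let $\nu\ge1$ be an integer, and put $w=16\nu^2$. One can compute masks $Q_1,\dots,Q_w$ with values in $\{0,\pm1,\pm\ii\}$ such that for every Hermitian $Z$, pointwise on $\hG$,
\[
 |I_{W,W'}(Z)|\le M^2\sum_{k=1}^w|I_{Q_k}(Z)|+g_Z,
 \qquad\text{where}\quad\|g_Z\|_{L^1}\le6M^22^{-\nu}\|Z\|_1 .
\]
\end{lemma}

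\begin{proof}
Every number in $[-1,1]$ is within $2^{-\nu}$ of a sum $\sum_{k\le\nu}\pm2^{-k}$. Apply this to the real and imaginary parts of $W/M$. We obtain
\[
 \widetilde W=M\sum_{k=1}^{2\nu}c_kP_k,\qquad |c_k|\le1,\quad P_k\colon G\to\{\pm1\},
\]
with $|\widetilde W|\le2M$ and $|W-\widetilde W|\le2^{1-\nu}M$. The last bound has a factor $\sqrt2$ to spare, so a numerical approximation of $W$ suffices as input. Define $\widetilde W'$ and $P'_k$ in the same way.

By \eqref{eq:upper}, the function $g_Z=|I_{W,W'}(Z)-I_{\widetilde W,\widetilde W'}(Z)|$ obeys the stated bound. Now expand $I_{\widetilde W,\widetilde W'}$ and use the polarization identity
\[
 I_{P,P'}=\frac14\sum_{m=0}^3\ii^mI_{P+\ii^mP'} .
\]
For sign masks $P,P'$, the mask $P+\ii^mP'$ equals $2Q$ if $m$ is even and $(1+\ii)Q$ if $m$ is odd, where $Q$ takes values in $\{0,\pm1,\pm\ii\}$. Hence $|I_{P+\ii^mP'}(Z)|\le4|I_Q(Z)|$. In total $4(2\nu)^2=w$ masks occur.
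\end{proof}

\subsection{Kashin families}

A finite family of masks $(W_\lambda)_{\lambda\in\Lambda}$ has the \emph{analysis operator}
\[
 V\colon\CC^G\to L^2(\hG\times\Lambda),\qquad Vx(\xi,\lambda)=\widehat{W_\lambda x}(\xi).
\]
By \eqref{eq:fourier}, $\|Vx\|_{L^2}^2=\sum_t|x(t)|^2\,\EE_\lambda|W_\lambda(t)|^2$. Therefore
\begin{equation}\label{eq:normV}
 \|V\|^2=\max_t\EE_\lambda|W_\lambda(t)|^2 .
\end{equation}

\begin{definition}
Let $0<\eta\le1/2$ and $M\ge1$. We call $(W_\lambda)_{\lambda\in\Lambda}$ an \emph{$(\eta,M)$-Kashin family} if all its masks are bounded by $M$, if $\|V\|\le2$, and if for every unit vector $x$ there is a function $u$ on $\hG\times\Lambda$ with
\[
 \|u\|_{L^\infty}\le M\qquad\text{and}\qquad\|V^*u-x\|\le\eta .
\]
\end{definition}

Sections~\ref{sec:convex} and~\ref{sec:certificate} turn a Kashin family into reliable masks. Section~\ref{sec:masks} constructs Kashin families.

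\section{Convex Geometry}\label{sec:convex}

Reliability follows from a robust null space property, in the spirit of \cite{KKRT}.

\begin{proposition}\label{prop:convex}
Suppose that
\begin{equation}\label{eq:nsp}
 \|Z\|_\infty\le\frac1{4r}\|Z\|_1+\frac{\kappa}{2r}\|1_\Omega\cA(Z)\|_{L^1}
\end{equation}
for all Hermitian $Z$ and all $\Omega$ of density at least $1-1/\kappa$. Then the masks are $(r,\kappa)$-reliable, and the first inequality in \eqref{eq:bilip} holds.
\end{proposition}

\begin{proof}
Put $Z=X^\sharp-X_0$. The objective value of $X^\sharp$ is at most that of $X_0$. With the triangle inequality, this gives
\[
 \tr Z+\kappa\|1_\Omega\cA(Z)\|_{L^1}\le2\kappa\|1_\Omega e\|_{L^1}.
\]
Since $-Z\le X_0$, the $k$-th largest eigenvalue of $-Z$ is at most that of $X_0$. So the negative part of $Z$ satisfies $\tr Z_-\le r\|Z\|_\infty+\tau_r(X_0)$. By \eqref{eq:nsp},
\begin{align*}
 \|Z\|_1=\tr Z+2\tr Z_-
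 &\le\tr Z+\tfrac12\|Z\|_1+\kappa\|1_\Omega\cA(Z)\|_{L^1}+2\tau_r(X_0)\\
 &\le\tfrac12\|Z\|_1+2\kappa\|1_\Omega e\|_{L^1}+2\tau_r(X_0).
\end{align*}
This is \eqref{eq:error}. For $Z=xx^*-zz^*$ we have $\|Z\|_1\le2\|Z\|_\infty$, so \eqref{eq:nsp} gives $\|Z\|_1\le2\kappa\|\cA(Z)\|_{L^1}$.
\end{proof}

\section{Constructing the Dual Certificate}\label{sec:certificate}

To prove \eqref{eq:nsp}, we approximate the functional $Z\mapsto\langle x,Zx\rangle$ by a combination of cross patterns with bounded coefficients. The cross patterns are indexed by the edges of a Cayley graph. The following constructive form of the Alon--Roichman theorem \cite{AR} is well known. For completeness we derive it in Section~\ref{sub:filters}.

\begin{lemma}\label{lem:bias}
Let $H$ be a finite abelian group and $0<\beta<1$. In time polynomial in $|H|$ and $1/\beta$, one can compute a list $A$ of $O(\beta^{-2}\log(2|H|))$ elements of $H$ such that $|\EE_{a\in A}\chi(a)|\le\beta$ for all nontrivial characters $\chi$.
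\end{lemma}

\begin{proposition}\label{prop:certificate}
Let $\eta=1/(32r)$. From an $(\eta,M)$-Kashin family indexed by $\Lambda$, one can compute $L$ masks with values in $\{0,\pm1,\pm\ii\}$ that satisfy the hypothesis of Proposition~\ref{prop:convex}, with
\[
 L\le C_2\,|\Lambda|\log(d|\Lambda|)\,r^2M^4\log^2(2rM),\qquad
 \kappa\le C_2\,r^4M^4\log^2(2rM).
\]
The running time is polynomial in $d$, $|\Lambda|$, $r$ and $M$.
\end{proposition}

\begin{proof}
\emph{The masks.} Identify $\Lambda$ with a cyclic group and put $H=\hG\times\Lambda$. Set
\[
 \beta=\frac{\eta}{8M^2},\qquad \nu=\Big\lceil\log_2\frac{6M^4}{\eta}\Big\rceil,\qquad
 w=16\nu^2,\qquad \delta=\frac{\eta^3}{64wM^4},\qquad\kappa=\frac{2r}{\delta}.
\]
Let $A$ be the list from Lemma~\ref{lem:bias}. We regard $(h,a)\in H\times A$ as an edge from $h$ to $h+a$. For $h=(\xi,\lambda)$ and $a=(\alpha,\mu)$, define
\[
 Y_Z(h,a)=I_{W_\lambda,\,\alpha W_{\lambda+\mu}}(Z)(\xi).
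\]
By \eqref{eq:fourier}, every vector $s$ satisfies
\begin{equation}\label{eq:edge}
 Y_{ss^*}(h,a)=Vs(h)\,\overline{Vs(h+a)} .
\end{equation}
For each $(\lambda,a)\in\Lambda\times A$, apply Lemma~\ref{lem:alphabet} to the pair $W_\lambda$, $\alpha W_{\lambda+\mu}$. Our list consists of all $L=|\Lambda||A|w$ masks obtained in this way. The measurements then split into groups of size $w$, one group for each edge. The bounds on $L$ and $\kappa$ follow from the choice of parameters.

\emph{Missing data.} Let $\Omega$ have density at least $1-1/\kappa\ge1-\delta$. Call an edge \emph{bad} if one of its $w$ measurements lies outside $\Omega$, and \emph{good} otherwise. The bad edges have density at most $w\delta$. Let $H_0$ be the set of vertices at which more than a fraction $\beta$ of the outgoing edges, or of the incoming edges, are bad. By Markov's inequality, $H_0$ has density at most $2w\delta/\beta=\eta^2/(4M^2)$.

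Let $f$ be a function on $H$ that vanishes on $H_0$. Expanding $f$ in characters shows that $\EE_{h,a}f(h)\overline{f(h+a)}$ differs from $|\EE f|^2$ by at most $\beta\|f\|_{L^2}^2$. The bad edges contribute at most $\beta\|f\|_{L^2}^2$ to this average, because $2|f(h)f(h+a)|\le|f(h)|^2+|f(h+a)|^2$. Hence
\begin{equation}\label{eq:mixing}
 \Big|\EE_{h,a}1_{\rm good}\,f(h)\overline{f(h+a)}-|\EE f|^2\Big|\le2\beta\|f\|_{L^2}^2 .
\end{equation}

\emph{The certificate.} Fix a unit vector $x$. Take the function $u$ from the definition of a Kashin family and set it to zero on $H_0$. This changes $u$ by at most $\eta/2$ in $L^2$, so now $\|V^*u-x\|\le2\eta$. Define the linear functional
\[
 \Psi(Z)=\EE_{h,a}1_{\rm good}\,\overline{u(h)}\,u(h+a)\,Y_Z(h,a).
\]
Let $s$ be a unit vector and put $f=\overline u\cdot Vs$. Then $\EE f=\langle V^*u,s\rangle$ and $\|f\|_{L^2}\le2M$. By \eqref{eq:edge} and \eqref{eq:mixing},
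\[
 \big|\Psi(ss^*)-|\langle x,s\rangle|^2\big|\le8\beta M^2+2\eta(2+2\eta)\le7\eta .
\]
Diagonalizing a Hermitian matrix $Z$, we conclude that
\[
 |\Psi(Z)-\langle x,Zx\rangle|\le7\eta\|Z\|_1 .
\]
On the other hand, all measurements of a good edge lie in $\Omega$. So Lemma~\ref{lem:alphabet} and the choice of $\nu$ give
\[
 |\Psi(Z)|\le M^2\,\EE_{h,a}1_{\rm good}|Y_Z|\le wM^4\|1_\Omega\cA(Z)\|_{L^1}+\eta\|Z\|_1 .
\]
Combine the last two estimates and maximize over $x$. Since $8\eta=1/(4r)$ and $wM^4\le\kappa/(2r)$, we obtain \eqref{eq:nsp}.
\end{proof}

\section{Constructing the Masks}\label{sec:masks}

\subsection{Sparse filters}\label{sub:filters}

Let $H$ be a finite abelian group, and let $n,b,q$ be positive integers with $n\mid b$. Given shifts $a_{\rho j}\in H$ and signs $s_{\rho j}\in\{\pm1\}$ for $\rho\in[qn]$ and $j\in[b]$, define operators $T,B\colon L^2(H\times\ZZ_n)\to L^2(H\times[qn])$ by
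\begin{align*}
 Tz(h,\rho)&=\frac1{\sqrt b}\sum_{j=1}^bs_{\rho j}\,z(h+a_{\rho j},\,j\bmod n),\\
 Bz(h,\rho)&=\frac1{\sqrt b}\sum_{j=1}^bz(h+a_{\rho j},\,j\bmod n).
\end{align*}
Both commute with translations by $H$. We call $(h,\rho,j)$ a \emph{tap}. It joins the \emph{output} $(h,\rho)$ to the \emph{input} $(h+a_{\rho j},j\bmod n)$. Every output has $b$ taps and every input has $qb$ taps. A uniformly random tap therefore has a uniformly distributed input and a uniformly distributed output.

\begin{definition}
Let $0<\varepsilon<1$. The operator $T$ is an \emph{$\varepsilon$-filter of length $b$} if, for all $z$,
\begin{equation}\label{eq:filter}
 \big|\|Tz\|_{L^2}^2-\|z\|_{L^2}^2\big|\le\varepsilon\|z\|_{L^2}^2
 \quad\text{and}\quad
 \|Bz\|_{L^2}^2\le(1+\varepsilon)\|z\|_{L^2}^2+b\,|\EE z|^2 .
\end{equation}
\end{definition}

A filter has $q$ times as many outputs as inputs. The next proposition shows that $q$ need not depend on $b$. If $n$ is of order $\log|H|$, it need not depend on $H$ either.

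\begin{proposition}\label{prop:filter}
Suppose that $q\ge C_0\varepsilon^{-2}(1+n^{-1}\log|H|)$. Then an $\varepsilon$-filter of length $b$ can be computed deterministically, in time polynomial in $|H|$, $2^n$, $b$ and $q$.
\end{proposition}

\begin{proof}
Put $R=qn$, $\Gamma=H\times\{\pm1\}$ and $g_{\rho j}=(a_{\rho j},s_{\rho j})$. For a nontrivial character $\chi$ of $\Gamma$ and $v\in L^2(\ZZ_n)$, let
\[
 X_\rho=\frac1{\sqrt b}\sum_{j=1}^b\chi(g_{\rho j})\,v(j\bmod n),\qquad
 \Delta_\chi(v)=\frac1R\sum_{\rho=1}^R|X_\rho|^2-\|v\|_{L^2}^2 .
\]

\emph{Reduction to finitely many conditions.} It suffices to achieve
\begin{equation}\label{eq:symbols}
 |\Delta_\chi(v)|\le\varepsilon\|v\|_{L^2}^2\qquad\text{for all $v$ and all $\chi\ne1$}.
\end{equation}
To see this, write $z(h,c)=\sum_\psi\psi(h)v_\psi(c)$, with $\psi$ ranging over the characters of $H$. The summands are orthogonal, and they remain so after applying $T$ or $B$. For $T$, use \eqref{eq:symbols} with $\chi(a,s)=s\psi(a)$, which is always nontrivial. For $B$ and $\psi\ne1$, use $\chi(a,s)=\psi(a)$. The remaining summand is mapped by $B$ to the constant $\sqrt b\,\EE z$. This gives \eqref{eq:filter}.

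Let $\cN$ be the set of all $v$ with entries in $\frac1{16}(\ZZ+\ii\ZZ)$ and $\|v\|_{L^2}\le2$. Its size is at most $e^{4n}(\sum_\zeta e^{-|\zeta|^2})^n=e^{O(n)}$, where $\zeta$ ranges over this lattice, and it can be listed in time $e^{O(n)}$. Every unit vector is within $1/16$ of $\cN$. If $|\Delta_\chi|\le\varepsilon/2$ on $\cN$, then the norm $N$ of the Hermitian form $\Delta_\chi$ satisfies $N\le\varepsilon/2+(\frac2{16}+\frac1{256})N$. So $N\le\varepsilon$.

Put $p=\lceil\log(|\Gamma||\cN|)\rceil=O(n+\log|H|)$. It now suffices to find $(g_{\rho j})$ with
\[
 \Phi:=\sum_{\chi\ne1}\sum_{v\in\cN}\big(2\Delta_\chi(v)/\varepsilon\big)^{2p}\le1 .
\]

\emph{Existence.} Let the $g_{\rho j}$ be independent and uniform on $\Gamma$. Then $\chi(g_{\rho j})$ is centered. Since $n\mid b$, we have $\frac1b\sum_j|v(j\bmod n)|^2=\|v\|_{L^2}^2$, and this is also $\EE|X_\rho|^2$. Thus Lemma~\ref{lem:bernstein} applies to every $v\in\cN$. As $R\ge C_0\varepsilon^{-2}(n+\log|H|)$, each term of $\Phi$ has expectation at most $e^{-2p}$ if $C_0$ is large enough. Hence $\EE\Phi\le e^{-p}<1/2$.

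\emph{Derandomization.} We use the method of conditional expectations \cite{AS}. Suppose some of the $g_{\rho j}$ have been fixed, and consider one pair $(\chi,v)$. Each $X_\rho$ is still a sum of independent terms. Its moments $\EE X_\rho^k\overline{X_\rho^l}$, for $k,l\le2p$, are computed by adding one term at a time and applying the binomial theorem. They determine the first $2p$ moments of $|X_\rho|^2-\|v\|_{L^2}^2$. A second binomial recursion, over $\rho$, gives $\EE\Delta_\chi(v)^{2p}$.

So the conditional expectation of $\Phi$ takes polynomially many arithmetic operations. Polynomially many bits of precision give it within $1/(4Rb)$. We fix the $Rb$ variables one after another, each time choosing the value in $\Gamma$ with the smallest computed conditional expectation. Each choice raises the true conditional expectation by at most $1/(2Rb)$. At the end, $\Phi\le1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bias}]
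Take a $\frac12$-filter with $n=1$, $b=\lceil1/\beta\rceil+1$ and $q=O(\log(2|H|))$. Let $A$ list the differences $a_{\rho j}-a_{\rho k}$ with $j\ne k$. For a nontrivial character $\chi$ of $H$,
\[
 1+(b-1)\EE_{a\in A}\chi(a)=\|B\chi\|_{L^2}^2\in[0,3/2].
\]
Hence $|\EE_{a\in A}\chi(a)|\le1/(b-1)\le\beta$.
\end{proof}

\subsection{Filters lower the peak}

If $z$ is bounded by $\theta$, then $|Tz|$ can be as large as $\theta\sqrt b$. The key lemma gives two conditions under which $Tz$ is nevertheless close to a function bounded by $\theta/\sqrt b$.

\begin{lemma}\label{lem:spread}
Let $T$ be an $\varepsilon$-filter of length $b$, and let $\|z\|_{L^\infty}\le\theta$.
\begin{enumerate}
\item[(i)] If the support of $z$ has density at most $\sigma$, then
\[
 \big\|(|Tz|-\theta/\sqrt b)_+\big\|_{L^2}^2\le(\varepsilon+b\sigma)\|z\|_{L^2}^2 .
\]
\item[(ii)] If $\theta'\ge\theta/\sqrt b$ and $\theta'\ge2b\|z\|_{L^2}/\varepsilon$, then, whatever the support of $z$,
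\[
 \big\|(|Tz|-\theta')_+\big\|_{L^2}\le3\sqrt\varepsilon\,\|z\|_{L^2} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The argument is a weighted version of Tanner's spectral bound on expansion \cite{Tanner}. Fix an output. Let $m_1,\dots,m_b$ be the values of $|z|$ at its taps, with sum $\Sigma$ and maximum $m\le\theta$. Since $\sum_jm_j^2\le m\Sigma$, at this output we have
\[
 b\,(|Tz|-\theta/\sqrt b)_+^2\le(\Sigma-m)^2\le\Sigma(\Sigma-m)\le\Sigma^2-\sum_jm_j^2 .
\]
Divide by $b$ and average over the outputs. The right-hand side becomes
\[
 \big\|B|z|\big\|_{L^2}^2-\|z\|_{L^2}^2\le\varepsilon\|z\|_{L^2}^2+b\,(\EE|z|)^2 .
\]
By Cauchy--Schwarz, $(\EE|z|)^2\le\sigma\|z\|_{L^2}^2$.

(ii) We may assume $z\ne0$. Let $U$ be the set of outputs with $|Tz|>\theta'$. Its density is at most $2\|z\|_{L^2}^2/\theta'^2\le\varepsilon^2/b^2$. For each input, let $\varphi$ be the fraction of its taps whose output lies in $U$. Then $\EE\varphi$ is the density of $U$. Hence the set $S=\{\varphi>\varepsilon/b\}$ has density at most $\varepsilon/b$.

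Split $z=z'+z''$ with $z'=1_Sz$. By (i),
\[
 \big\|(|Tz'|-\theta')_+\big\|_{L^2}^2\le2\varepsilon\|z\|_{L^2}^2 .
\]
By Cauchy--Schwarz, $|Tz''|^2$ at an output is at most the sum of $|z''|^2$ over its $b$ taps. Averaging gives
\[
 \|1_UTz''\|_{L^2}^2\le b\,\EE\big(\varphi|z''|^2\big)\le\varepsilon\|z\|_{L^2}^2 .
\]
Finally, $(|Tz|-\theta')_+\le(|Tz'|-\theta')_++1_U|Tz''|$ pointwise, and $\sqrt2+1<3$.
\end{proof}

\subsection{Filters in parallel}

For Theorem~\ref{thm:main}(a), we use one filter for each dyadic range of values of $|\widehat x|$.

\begin{proposition}\label{prop:parallel}
For $0<\eta\le1/2$, one can compute an $(\eta,M)$-Kashin family with
\[
 |\Lambda|\le C_3\eta^{-4}\log^4d,\qquad M^2\le C_3\eta^{-4}\log^3d,
\]
in time polynomial in $d$ and $1/\eta$.
\end{proposition}

\begin{proof}
Put $J=\lceil\log_2d\rceil$, $\varepsilon=\eta^2/(16J)$ and $q=\lceil C_0\varepsilon^{-2}(1+\log d)\rceil$. For $0\le k<J$, let $T_k$ be an $\varepsilon$-filter of length $b_k=\lceil\varepsilon4^k\rceil$, with $H=\hG$ and $n=1$. Define
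\[
 Vx(\xi,\rho,k)=T_k\widehat x(\xi,\rho).
\]
By \eqref{eq:fourier}, this is the analysis operator of $qJ$ masks $W_{\rho,k}$, and $\|V\|^2\le2$. Moreover $\EE_\rho|W_{\rho,k}(t)|^2=\|T_k\widehat{e_t}\|_{L^2}^2\le2$. So all masks are bounded by $\sqrt{2q}$.

Let $x$ be a unit vector. Let $z_0$ be the restriction of $\widehat x$ to $\{|\widehat x|\le2\}$. For $1\le k<J$, let $z_k$ be its restriction to $\{2^k<|\widehat x|\le2^{k+1}\}$. Then $\widehat x=\sum_kz_k$, and the support of $z_k$ has density at most $4^{-k}$. Note that $2^{k+1}/\sqrt{b_k}\le2/\sqrt\varepsilon$, and put
\[
 u_k=\clip_{2/\sqrt\varepsilon}(T_kz_k).
\]
If $b_k=1$, then $u_k=T_kz_k$. Otherwise $b_k4^{-k}\le2\varepsilon$, and Lemma~\ref{lem:spread}(i) gives $\|u_k-T_kz_k\|_{L^2}^2\le3\varepsilon\|z_k\|_{L^2}^2$. In both cases, by \eqref{eq:filter},
\[
 \|T_k^*u_k-z_k\|_{L^2}\le(\sqrt{6\varepsilon}+\varepsilon)\|z_k\|_{L^2}\le4\sqrt\varepsilon\,\|z_k\|_{L^2}.
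\]
Set $u(\xi,\rho,k)=Ju_k(\xi,\rho)$. The Fourier transform of $V^*u$ is $\sum_kT_k^*u_k$. Hence
\[
 \|V^*u-x\|\le4\sqrt\varepsilon\sum_k\|z_k\|_{L^2}\le4\sqrt{\varepsilon J}=\eta .
\]
The claim follows with $M=\max(2J/\sqrt\varepsilon,\sqrt{2q})$.
\end{proof}

\subsection{Filters in series}

To make $M$ independent of $d$, we compose filters of decreasing length. After each round, the new mask indices are absorbed into the group $H$. The next filter then mixes different masks as well as different frequencies.

\begin{proposition}\label{prop:series}
For every $0<\eta\le1/2$ there is $M=M(\eta)$ such that, in time polynomial in $d$, one can compute an $(\eta,M)$-Kashin family with $|\Lambda|\le(\log d)^{C_4\log\log\log d}$.
\end{proposition}

\begin{proof}
\emph{Parameters.} Put $\gamma=\eta/50$ and
\[
 b_j=2^{\lceil(6/5)^j\rceil},\qquad\theta_j=b_j^2,\qquad\varepsilon_j=j^{-4}.
\]
Choose $j_0=j_0(\eta)\ge1$ so large that $\sum_{j>j_0}j^{-2}\le\gamma$ and
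\begin{equation}\label{eq:schedule}
 \theta_{j-1}\ge b_j^{3/2}=\theta_j/\sqrt{b_j}\ge4b_j/\varepsilon_j\qquad\text{for all }j>j_0 .
\end{equation}
This is possible because $2>\frac32\cdot\frac65$ and $b_j$ grows doubly exponentially. Let $K\ge j_0$ be minimal with $\theta_K\ge\sqrt d$. If $K>j_0$, then $K=O(\log\log d)$ and $b_K\le2d$. Let $n_0$ be the least power of two that is at least $\log_2d$.

\emph{Construction.} Let $V_Kx$ consist of $n_0$ copies of $\widehat x$, so that $|\Lambda_K|=n_0$. Suppose $V_j\colon\CC^G\to L^2(\hG\times\Lambda_j)$ has been defined for some $j>j_0$, and that $n_0$ divides $|\Lambda_j|$. Put $n=n_0$ if $b_j\ge n_0$, and $n=1$ otherwise. In both cases $n\mid b_j$. By relabelling $\Lambda_j$, identify
\[
 \hG\times\Lambda_j=H\times\ZZ_n,\qquad H=\hG\times\ZZ_{|\Lambda_j|/n}.
\]
Let $T_j$ be an $\varepsilon_j$-filter of length $b_j$ on this set, with the least $q=q_j$ allowed by Proposition~\ref{prop:filter}. Its outputs form a set $\hG\times\Lambda_{j-1}$ with $|\Lambda_{j-1}|=q_j|\Lambda_j|$. Put $V_{j-1}=T_jV_j$.

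Finally, let $V=V_{j_0}$, $\Lambda=\Lambda_{j_0}$ and $M=\theta_{j_0}$. Each function $Vx(\cdot,\lambda)$ is a fixed linear combination of translates of $\widehat x$. So $V$ is the analysis operator of a family of masks $W_\lambda$. Since $\sum_{j>j_0}\varepsilon_j\le\gamma$, every product of consecutive $T_j$ has norm at most $2$, and
\begin{equation}\label{eq:isometry}
 \|V\|\le2,\qquad\|V^*V-\mathrm{Id}\|\le2\gamma .
\end{equation}

\emph{Size.} As long as $|\Lambda_j|\le d$, we have $\log|H|\le2n_0$. Then $q_j\le C_5j^8$ if $b_j\ge n_0$, and $q_j\le C_5j^8n_0$ otherwise. The second case requires $(6/5)^j<\log_2n_0$, so it occurs $O(\log\log\log d)$ times. There are $O(\log\log d)$ rounds in total. The product of $n_0$ and all these bounds is therefore at most
\[
 (\log\log d)^{O(\log\log d)}\cdot n_0^{O(\log\log\log d)}=(\log d)^{O(\log\log\log d)} .
\]
For $d$ above a universal constant, this is at most $d$, so the assumption $|\Lambda_j|\le d$ holds throughout by induction. The finitely many remaining $d$ are covered by enlarging $C_4$. Since $2^{n_0}\le d^2$, all filters are computed in polynomial time.

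\emph{Bounded representations.} Let $x$ be a unit vector. Put
\[
 u_K=V_Kx,\qquad u_{j-1}=\clip_{\theta_{j-1}}(T_ju_j).
\]
Then $\|u_j\|_{L^\infty}\le\theta_j$ for all $j$. Clipping does not increase norms, so $\|u_j\|_{L^2}\le2$. By \eqref{eq:schedule} and Lemma~\ref{lem:spread}(ii),
\[
 \|u_{j-1}-T_ju_j\|_{L^2}\le6j^{-2}.
\]
The later filters enlarge each of these errors by a factor of at most $2$. Thus $u=u_{j_0}$ satisfies
\begin{equation}\label{eq:flat}
 \|u\|_{L^\infty}\le M,\qquad\|u\|_{L^2}\le2,\qquad\|Vx-u\|_{L^2}\le12\gamma .
\end{equation}
Together with \eqref{eq:isometry}, this gives $\|V^*u-x\|\le26\gamma$.

\emph{Bounded masks.} Apply \eqref{eq:flat} to $x=e_t$. Since $|Ve_t(\xi,\lambda)|=|W_\lambda(t)|$, we get
\[
 \EE_\lambda\big(|W_\lambda(t)|-M\big)_+^2\le(12\gamma)^2\qquad\text{for every }t\in G .
\]
Let $V'$ be the analysis operator of the masks $\clip_MW_\lambda$. By \eqref{eq:normV}, $\|V'\|\le2$ and $\|V-V'\|\le12\gamma$. For every unit vector $x$, the corresponding $u$ therefore satisfies
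\[
 \|V'^*u-x\|\le26\gamma+24\gamma=\eta .
\]
So the clipped masks form an $(\eta,M)$-Kashin family.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Put $\eta=1/(32r)$. Take the Kashin family from Proposition~\ref{prop:parallel} for part (a), and from Proposition~\ref{prop:series} for part (b). Proposition~\ref{prop:certificate} turns it into masks with values in $\{0,\pm1,\pm\ii\}$, with the stated bounds on $L$, on $\kappa$ and on the running time. By Proposition~\ref{prop:convex}, these masks are $(r,\kappa)$-reliable. The same proposition and \eqref{eq:upper} give \eqref{eq:bilip}.
\end{proof}

\section{Converse Bound}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
The $l$-th pattern of $e_t$ is the constant $|D_l(t)|^2\in[0,1]$. For $s\ne t$ we have $\|e_se_s^*-e_te_t^*\|_1=2$. By \eqref{eq:bilip}, there is then an $l$ with
\[
 \big||D_l(s)|^2-|D_l(t)|^2\big|\ge1/\kappa .
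\]
Cut $[0,1]$ into $\lfloor\kappa\rfloor+1$ intervals of length less than $1/\kappa$. The $d$ points $(|D_l(t)|^2)_{l\le L}$ lie in different cells of the resulting grid in $[0,1]^L$. Hence $d\le(1+\kappa)^L$.
\end{proof}

\section{Conclusion}

PhaseLift needs no randomness, even when the measurements must be diffraction patterns of masks over a five-letter alphabet. Polylogarithmically many deterministic masks give recovery of all signals, and slightly more give dimension-free stability. The argument uses the masks only through two properties: every signal has a representation with bounded coefficients, and relative phases are measured along an expander. Both can be enforced by a polynomial number of conditions on character sums.

\end{document}
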